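\documentclass[a4paper,10pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{result}[theorem]{Result}
\newtheorem{corollary}[theorem]{Corollary}

\def\PG{\mathrm{PG}}
\def\F{\mathbb{F}_p}
\def\K{\mathbb{K}}
\def\S{\mathcal{S}}
\def\A{\mathcal{A}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\Ha{\mathcal{H}_\mathcal{S}}

\title{Partial covers of $\PG(n,p)$ beyond the Blokhuis bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for every large prime $p$, a minimal blocking set of $\PG(n,p)$ with at most $(3/2+c)p$ points is a line or a projective triangle. So the bound $3(p+1)/2$ of Blokhuis is followed by a gap whose length is linear in $p$. This follows from a structure theorem for partial covers: if at most $(3/2+c)p$ hyperplanes leave $h\leq cp^n$ points uncovered, then they include all but $3h/p^{n-1}$ hyperplanes of a pencil or of a dual projective triangle. The constant $c$ cannot be larger than $1/6$.
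\end{abstract}

\section{Introduction}

Throughout, $p$ is an odd prime, $\K$ is the algebraic closure of $\F$, and $\PG(n,p)$ is the projective space of dimension $n\geq 2$ over $\F$.

Let $\S$ be a set of hyperplanes of $\PG(n,p)$. As in \cite{DSV}, a point on no member of $\S$ is a {\em hole}, and $\Ha$ is the set of holes. If there are no holes, then $\S$ is a {\em cover}; otherwise it is a {\em partial cover}. The dual of a cover is a {\em blocking set}, a point set meeting every hyperplane. Covers and blocking sets are {\em minimal} if they are minimal under inclusion. A hyperplane meeting a blocking set in a single point is a {\em tangent hyperplane}.

Two minimal covers are central here. A {\em pencil} consists of the $p+1$ hyperplanes through an $(n-2)$-space. A {\em triangle} consists of the $3(p+1)/2$ hyperplanes
$$X_i=\sigma X_j,\qquad i,j\in\{0,1,2\},\ i\neq j,\quad \sigma\mbox{ a square in $\F$ (possibly $0$)},$$
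where $X_0,X_1,X_2$ are independent linear forms. Their duals are the {\em line} and the {\em projective triangle}.\\

Dodunekov, Storme and Van de Voorde \cite{DSV} showed that a partial cover by $p+a$ hyperplanes, $a<(p-2)/3$, with at most $p^{n-1}$ holes contains $p$ members of a pencil. We will use one of their tools.

\begin{result}\cite[Theorem 7]{DSV}\label{tangents}
Every point of a minimal blocking set $B$ of $\PG(n,p)$, $|B|\leq 2p$, lies on at least $(2p+1-|B|)p^{n-2}$ tangent hyperplanes.
\end{result}

Their description rests on the following theorem of Blokhuis.

\begin{result}\cite{B}\label{blokhuis}
A blocking set of $\PG(2,p)$ with fewer than $3(p+1)/2$ points contains a line.
\end{result}

Sz\H{o}nyi and Weiner \cite{SzW} proved a stability version of Result \ref{blokhuis} which allows a quadratic number of holes. For planes of prime power order $q$, Sziklai \cite{Sz2} has recently shown that minimal blocking sets with fewer than $3(q+1)/2$ points are linear, unless their exponent $e$ satisfies $p^e\in\{3,4\}$. Both results concern sets below the Blokhuis bound. At the bound itself, the minimal blocking sets were determined for $p<41$ in \cite{BBW}; there are sporadic examples for $p=7$ and $p=13$. Above the bound, the closest earlier result concerns blocking sets $B$ of {\em R\'edei type}, that is, with $|B|-p$ collinear points. It is due to Lov\'asz and Schrijver, and to G\'acs.

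\begin{result}\cite{LS,G}\label{gacs}
A minimal blocking set of R\'edei type in $\PG(2,p)$ is a line, is a projective triangle, or has more than $p+\lfloor 2(p-1)/3\rfloor$ points.
\end{result}

In Theorem \ref{main}, we describe all sets of at most $(3/2+c)p$ hyperplanes of $\PG(n,p)$ with at most $cp^n$ holes, where $c>0$ is an absolute constant and $p$ is large. Such a set contains all but $3|\Ha|/p^{n-1}$ members of a pencil or a triangle. In Corollary \ref{gap}, we deduce that a gap of linear length, as in Result \ref{gacs}, exists for {\em all} minimal blocking sets. We do not compute $c$, and we do not reach the constant $5/3$ of Result \ref{gacs}.\\

The proof regards the lines of a planar partial cover as invariant lines of a polynomial vector field. Such a vector field underlies the work of Sziklai \cite{Sz1,Sz2}, and the idea of passing a curve of low degree through the holes comes from \cite{SzW}. Bounding the number of invariant lines by means of the inflection curve is classical, see \cite{AGL,MP}, and \cite{FP} for webs. The main new step is Lemma \ref{double}, which shows that few points lie on exactly two of the lines. It uses interpolation in the space of points with a direction, as in \cite{ESZ}, in the manner of list decoding \cite{Su}. Lemma \ref{pencils} adapts the power sum method of \cite{LS,G} to a situation with errors.

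\section{Partial covers of $\PG(2,p)$}\label{plane}

In this section, $p$ runs through a sequence of primes tending to infinity, and for each of them $\S$ is a set of lines of $\PG(2,p)$ with
$$|\S|\leq (3/2+o(1))p,\qquad |\Ha|=o(p^2).$$
We show that $\S$ contains almost all of a pencil or a triangle. The words {\em fixed} and {\em bounded} mean independent of $p$, and $\Omega(p)$ means at least $\kappa p$ for a fixed $\kappa>0$. We pass to subsequences without comment, so a quantity which is not $o(p)$ may be assumed to be $\Omega(p)$.

Points, lines, curves and coordinates are taken over $\K$, and those defined over $\F$ are called {\em rational}. Lines are viewed as points of the dual plane, so a line may {\em belong to} a curve of the dual plane. A curve of degree one in the dual plane is also called a pencil.

Let $\gamma=(\gamma_0,\gamma_1,\gamma_2)$ be forms of equal degree with $\sum X_i\gamma_i=0$. A line is {\em invariant} if, at each of its points, $\gamma$ is a scalar multiple of the coordinate vector of the line.

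\begin{lemma}\label{field}
There are forms $\gamma_0,\gamma_1,\gamma_2$ of degree $D\leq(1/2+o(1))p$, without common factor and with $\sum X_i\gamma_i=0$, and there is a set $\A\subseteq\S$ of $N\geq p+D-o(p)$ invariant lines, each of which divides the non-zero form $R^*=\sum X_i^p\gamma_i$.
\end{lemma}
\begin{proof}
Counting coefficients gives a non-zero form of degree $f\leq\sqrt{2|\Ha|}$ which vanishes at all holes. Its product with the equations of the lines of $\S$ vanishes on $\PG(2,p)$, so it lies in the ideal generated by the forms $X_i^pX_j-X_iX_j^p$. Hence it equals $g\sum X_i^p\gamma_i$, where $g$ is a form, $\sum X_i\gamma_i=0$, and the $\gamma_i$ have no common factor. Their degree is $D=|\S|+f-p-\deg g$.

Let $\A$ consist of the lines of $\S$ not dividing $g$. Then $N\geq p+D-f$. Take rational coordinates in which a given line of $\A$ is $X_2=0$. On this line, $X_0\gamma_0+X_1\gamma_1=X_0^p\gamma_0+X_1^p\gamma_1=0$. So $\gamma_0=\gamma_1=0$ there, and the line is invariant.
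\end{proof}

If the lines of $\A$ are concurrent, then $\S$ contains $p-o(p)$ lines of a pencil. From now on, we assume that they are not. We write $R$ for the product of their equations, and note that $N>2D$ and $\deg(R^*/R)=o(p)$.

In affine coordinates $x=X_1/X_0$, $y=X_2/X_0$, put
$$P=-\gamma_2(1,x,y),\qquad Q=\gamma_1(1,x,y).$$
Then $\gamma_0(1,x,y)=yP-xQ$, so $P$ and $Q$ are coprime. A line with direction $(u,v)$ is invariant if and only if $uQ-vP$ vanishes on it. Under an affine change of coordinates, $(P,Q)$ transforms as a vector field, up to a constant factor.

A {\em vertex} is a point on at least two lines of $\A$, and a {\em double point} is a point on exactly two. A point is {\em radial} if $P$ and $Q$ vanish there and their Jacobian matrix is a non-zero scalar matrix. Let $z$ be a vertex on $\ell\in\A$. The lines through $z$ different from $\ell$ form an affine line. The average, in this affine line, of the other members of $\A$ through $z$ is called the {\em centroid} of $(\ell,z)$. It does not depend on coordinates, and it is defined by part (a) below, since $D<p$. At a double point, the centroid is just the second line.

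\begin{lemma}\label{centroid}
Put $\rho=3D-1-N$.
\begin{itemize}
\item[(a)] A line of $\A$ has at most $D$ vertices, and a point lies on at most $D$ lines of $\A$.
\item[(b)] Any line $\ell$ meets the lines of $\A\setminus\{\ell\}$ in at least $D-\rho$ points.
\item[(c)] Let $\ell\in\A$ be the line $y=0$, with no vertex at infinity. Write $Q=yM$ and $\varphi=x-P/M$. Then $M$ and $\varphi_x$ are not identically zero on $\ell$, and the restriction $\nu(x)$ of $-\varphi_y/\varphi_x$ to $\ell$ is a quotient $w_1/w_0$ of polynomials of degree at most $\rho$. For all but at most $\rho$ vertices $z=(x_0,0)$, we have $w_0(x_0)\neq0$, the centroid of $(\ell,z)$ is the line $x=x_0+\nu(x_0)y$, and $z$ is a double point or is radial.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\ell$ be any line. Choose coordinates in which it is $y=0$ and no other line of $\A$ meets it at infinity. Suppose that $\mu\geq1$ lines of $\A\setminus\{\ell\}$ pass through $z=(x_0,0)$, say the lines $x=x_0+c_iy$. Being invariant, they all divide $(x-x_0)Q-yP$. The numbers $\mu$ add up to at least $N-1$.

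If $\ell$ is not invariant, then $Q(x,0)$ is non-zero and has order at least $\mu-1$ at $x_0$. So there are at least $N-1-D\geq D-\rho$ such points $z$.

Now let $\ell$ be invariant, and define $M$ and $\varphi$ as in (c). Then
\begin{equation}\label{polar}
G:=(x-x_0)M-P=M(\varphi-x_0)=G_1\prod_{i=1}^{\mu}(x-x_0-c_iy)
\end{equation}
for a polynomial $G_1$. In particular, $P(z)=0$. As $P$ and $Q$ are coprime, $P(x,0)\neq0$, so there are at most $D$ points $z$. This proves (a), since every point is missed by some line of $\A$.

If $M(x,0)=0$, then (\ref{polar}) gives $N-1\leq\deg P\leq D$, which is false. If $\varphi_x(x,0)=0$, then $\varphi(x,0)$ is a constant $x_1$, because its degree is less than $p$. By (\ref{polar}), the points with $x_0\neq x_1$ then account for at most $\deg M\leq D-1$ lines. So $N-1\leq 2D-1$, which is false as well.

Consider the restrictions to $\ell$ of
$$M^2\varphi_x=MG_x-GM_x\qquad\mbox{and}\qquad -M^2\varphi_y=GM_y-MG_y.$$
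They are polynomials of degree at most $2D-2$, independent of $z$, and the first is non-zero. By (\ref{polar}), both are divisible by $W=\prod_z(x-x_0)^{\mu-1}$. Hence the number of points $z$ is at least $N-1-(2D-2)=D-\rho$, which proves (b).

Let $w_0,w_1$ be the two quotients by $W$. Since $\deg W\geq N-1-D$, they have degree at most $\rho$. By (\ref{polar}), the pair $(w_0(x_0),w_1(x_0))$ is a non-zero multiple of $M(z)G_1(z)\,(\mu,\sum c_i)$. So if $w_0(x_0)\neq0$, then $\nu(x_0)=\sum c_i/\mu$ and $M(z)\neq0$. If moreover $\mu\geq2$, then $(P,Q)$ agrees with $M(z)(x-x_0,y)$ to first order at $z$, so $z$ is radial.
\end{proof}

Parts (a) and (b) give $\rho\geq0$. Together with Lemma \ref{field}, this yields
$$D=(1/2+o(1))p,\qquad N=(3/2+o(1))p,\qquad \rho=o(p).$$
We fix a line at infinity which is not invariant and contains no vertex. The vertices of $\ell$ with the properties in (c) are called {\em good} for $\ell$.

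Let $\delta=u\,\partial/\partial x+v\,\partial/\partial y$, where $u,v$ are new variables, and put
$$J(x,y;u,v)=u\,\delta Q-v\,\delta P,\qquad E=J(x,y;P,Q).$$
The curve $E=0$ is the inflection curve of the vector field, and $\deg E\leq 3D-1$.

\begin{lemma}\label{identity}
The polynomial $E$ is a non-zero multiple of $R$, so $\deg(E/R)\leq\rho$. Let $\ell$ and $\nu$ be as in Lemma \ref{centroid}(c), and assume that $\ell$ does not divide $R^*/R$. Write $[f]$ for the restriction of $(f_y+\nu f_x)/f$ to $\ell$. Then
$$[E/y]-3[R^*/y]=-\nu'.$$
\end{lemma}
\begin{proof}
Substituting $Q=yM$ and $P=(x-\varphi)M$ gives
$$E=yM^3\Xi,\qquad \Xi=(x-\varphi)\varphi_x+y\varphi_y.$$
So $E/y$ is a polynomial whose restriction to $\ell$ is $PM^2\varphi_x\neq0$. As this holds for every $\ell\in\A$, the first assertion follows.

On $\ell$ we have $\varphi_y+\nu\varphi_x=0$, and hence $\varphi_{xy}+\nu\varphi_{xx}=-\nu'\varphi_x$. Therefore $[\Xi]=-\nu'$ and $[E/y]=3[M]-\nu'$.

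In any coordinates over $\K$, we have $R^*=\sum\pi_i\gamma_i$, where the $\pi_i$ are $p$-th powers of linear forms. As $\ell$ is rational, $\pi_2$ is a scalar multiple of $y^p$. Thus $R^*/y\equiv M(\pi_1-\pi_0\varphi)$ modulo $y^{p-1}$. The derivatives of the $\pi_i$ vanish, so $[R^*/y]=[M]$.
\end{proof}

A {\em web of type $(k,e)$} is a non-zero polynomial $\Psi(x,y;u,v)$ which is homogeneous of degree at most $k$ in $u,v$ and has degree at most $e$ in $x,y$. It {\em contains} a line with direction $(u,v)$ if $\Psi(z;u,v)=0$ for all $z$ on that line. In that case $\delta\Psi$ vanishes there too. A line imposes $e+1$ linear conditions on $(k+1)(e+1)(e+2)/2$ coefficients. So for every fixed $\kappa>0$, some web of type $(k,e)$, with $k$ bounded and $e\leq\kappa p$, contains all lines of $\A$. We may take it squarefree.

\begin{lemma}\label{web}
A squarefree web $\Psi$ of type $(k,e)$, $e<p$, factors as $\Psi_0\Psi_1$, where $\delta\Psi_0=0$ and $\Psi_1$ is coprime to $\delta\Psi_1$. Moreover:
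\begin{itemize}
\item[(a)] $\Psi_0$ is a form in $u$, $v$, $uy-vx$, so it defines a curve $\Gamma_\Psi$ of degree at most $k$ in the dual plane.
\item[(b)] There is a non-zero polynomial $\Delta(x,y)$ of degree at most $(2k+1)e$ such that $u^{2k}\Delta$ and $v^{2k}\Delta$ lie in the ideal $(\Psi_1,\delta\Psi_1)$.
\item[(c)] All but at most $(2k+1)e$ lines contained in $\Psi$ belong to $\Gamma_\Psi$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Psi_0$ be the product of the irreducible factors $\psi$ with $\delta\psi=0$. Any other irreducible factor $\psi$ does not divide $\delta\psi$, which has smaller degree in $x,y$. So $\Psi_1$ and $\delta\Psi_1$ are coprime.

Since $e<p$, Taylor's formula gives $\Psi_0=\Psi_0(0,y-xv/u;u,v)$. So $u^j\Psi_0=H(u,v,uy-vx)$ for a form $H$ and some $j\geq0$. If $j>0$, then $H(0,v,-vx)=0$ and we can cancel a factor $u$. This proves (a).

For (b), take the resultant of $\Psi_1$ and $\delta\Psi_1$ as forms in $u,v$, or $\Delta=\Psi_1$ if $\Psi_1$ does not involve $u,v$. Every line contained in $\Psi_1$ divides $\Delta$, which gives (c).
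\end{proof}

The next two lemmas deal with lines belonging to a curve of bounded degree.

\begin{lemma}\label{curved}
Let $\Gamma$ be a reduced curve of bounded degree in the dual plane, with an irreducible component $\Gamma_1$ of degree at least $2$. Call a vertex {\em full} if all lines of $\A$ through it belong to $\Gamma$, and at least two of them belong to $\Gamma_1$. Then there cannot be $\Omega(p)$ lines in $\A\cap\Gamma_1$ having $\Omega(p)$ full vertices each.
\end{lemma}
\begin{proof}
Suppose that there are. For large $p$, the curve $\Gamma_1$ has a bounded number of flexes, and its envelope $C$ is an irreducible curve of bounded degree which is not a line. A line $\ell$ which is a smooth point of $\Gamma_1$ touches $C$ in a point $z_\ell$, dual to the tangent of $\Gamma_1$ at $\ell$. A given point is $z_\ell$ for boundedly many $\ell$.

We discard the lines $\ell$ that are singular points of $\Gamma$ or flexes of $\Gamma_1$. We also discard those for which $z_\ell$ is at infinity, is singular on $C$, or lies on a component of $(E/R)(R^*/R)$ different from $C$. By B\'ezout's theorem, this removes $o(p)$ lines. Each line of $\A$ meets $C$ in boundedly many points. So among the $\Omega(p)$ remaining lines there is one, $\ell$, for which the number $\mu$ of other lines of $\A$ through $z_\ell$ is bounded. We take $\ell$ to be $y=0$ and $z_\ell$ to be the origin.

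First, we determine the pole of $\nu$ at $0$. Represent the line through $(x,0)$ with direction $(c,1)$ by the pair $(x,c)$. Then $\ell$ is the point at infinity of the $c$-axis. It is a smooth point of $\Gamma$ with tangent $x=0$, and it is not a flex. So, with $t=\deg\Gamma$, the curve $\Gamma$ has an equation
$$F(x,c)=xc^{t-1}+f_2(x)c^{t-2}+\dots+f_t(x),\qquad b:=-f_2(0)\neq0.$$
In an algebraic closure of $\K((x))$, exactly one root $c$ of $F$ has a pole. It has the form $b/x+\cdots$, and it is a root of the factor $F_1$ defining $\Gamma_1$. Taking the envelope of the corresponding lines, we find that $C$ is given near the origin by $y=x^2/(4b)+\cdots$.

For a set $I$ of roots of $F$ which contains a root of $F_1$, let $c_I$ be its average. The product $\Theta(x,T)=\prod_I(T-c_I)$ is symmetric in the roots of $F_1$ and in those of $F/F_1$. So it lies in $\K[x,1/x,T]$ and has bounded degrees. By Lemma \ref{centroid}(c), the rational function $\Theta(x,\nu(x))$ has degree $o(p)$ and vanishes at every good full vertex of $\ell$ other than the origin. Hence it is zero, and $\nu=c_I$ for some $I$. The roots of $F_1$ are conjugate over $\K(x)$ and $\nu\in\K(x)$, so we may assume that $I$ contains the root with a pole. With $i=|I|$, we obtain
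$$\nu=\frac{b}{ix}+\cdots.$$

Now we compare the coefficients of $x^{-2}$ in Lemma \ref{identity}. Let $j$ and $j^*$ be the multiplicities of $C$ in $E$ and $R^*$; both are $o(p)$. Near the origin, $E/y$ is the product of a unit, of $\mu$ factors $x-cy$, and of $(y-x^2/(4b)-\cdots)^j$. The same holds for $R^*/y$, with $j^*$ in place of $j$. The coefficient of $x^{-2}$ in $[f]$ is $0$ if $f$ is a unit, is $b/i$ if $f=x-cy$, and is $2b/i-4b$ if $f=y-x^2/(4b)-\cdots$. In $-\nu'$ it is $b/i$. After division by $b/i$, this gives
$$(j-3j^*)(2-4i)-2\mu\equiv1\pmod p.$$
The left-hand side is an even integer of absolute value $o(p)$, a contradiction.
\end{proof}

\begin{lemma}\label{pencils}
Let $O_1\neq O_2$ be points. Only $o(p)$ lines $\ell\in\A$ through $O_1$ have the property that the centroid of $(\ell,z)$ passes through $O_2$ for every good vertex $z$ of $\ell$.
\end{lemma}
\begin{proof}
In this proof only, we use affine coordinates in which the lines through $O_1$ are vertical and those through $O_2$ are horizontal. Suppose that there are at least $\kappa p$ vertical lines with the stated property, where $0<\kappa<1$ is fixed, and call them {\em marked}. Let $\U$ be the set of lines of $\A$ through neither $O_1$ nor $O_2$. We write $m\in\U$ as $y=a_mx+b_m$, where $a_m\neq0$.

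{\bf Step 1:} Linear relations on $\U$. At an affine good vertex of a marked line, the slopes of the other lines add up to zero. The marked lines have $o(p^2)$ vertices that are not good, so a non-zero polynomial $H(x,y)$ of degree $o(p)$ vanishes at all the affine ones. If $f$ is a multiple of $H$ of degree less than $\kappa p$, then
\begin{equation}\label{sum1}
\sum_{m\in\U}a_mf(x,a_mx+b_m)=0,
\end{equation}
since this polynomial in $x$ has a zero for each marked line.

Take a squarefree web $\Psi=\Psi_0\Psi_1$ of type $(k,e)$ containing $\U$, with $k$ bounded and $e=\lfloor\kappa p/10\rfloor$. Let $\U'$ consist of the lines of $\U$ which do not divide $H$ and do not belong to $\Gamma_\Psi$. After a generic translation of $x$, the polynomial $A(y)=H(0,y)$ is non-zero and satisfies $A(b_m)\neq0$ for all $m\in\U'$, and the polynomials $\Psi_1(0,y;1,a)$ and $(\delta\Psi_1)(0,y;1,a)$ are coprime in $\K[a,y]$.

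Fix an integer $i$. We claim that
\begin{equation}\label{sum2}
\sum_{m\in\U}a_m\frac{\partial^i\Phi}{\partial y^i}(a_m,b_m,b_m)=0
\end{equation}
whenever $\Phi(a,b,y)$ is divisible by $A(y)^{i+1}$, has total degree at most $i$ in $a,b$, and has degree at most $\kappa p/2$ in $y$.

Indeed, for $r\leq i$, the polynomial $A^{r+1}-(A-H)^{r+1}$ is a multiple of $H$, has degree $o(p)$, and is congruent to $A^{r+1}$ modulo $x^{r+1}$. So if $\psi(y)$ is a multiple of $A^{r+1}$ of degree at most $2\kappa p/3$, then it is congruent modulo $x^{r+1}$ to a polynomial $f$ allowed in (\ref{sum1}). The coefficient of $x^r$ gives $\sum a_m^{r+1}\psi^{(r)}(b_m)=0$. It suffices to prove (\ref{sum2}) for $\Phi=a^rb^s\chi(y)$, with $r+s\leq i$ and $A^{i+1}\mid\chi$. The polynomial $y^s\chi^{(i)}$ is a linear combination of the $(y^{s-l}\chi)^{(i-l)}$, $0\leq l\leq s$. So it equals $\psi^{(r)}$ for a polynomial $\psi$ as above, and the claim follows.

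{\bf Step 2:} The set $\U'$ belongs to a curve of bounded degree. Let $d$ be a large fixed integer, and put $i=d+3k+2$. Since $\binom{d+2}{2}(e+1)>Ni$, there is a non-zero polynomial $F(a,b,y)$, of total degree at most $d$ in $a,b$ and of degree at most $e$ in $y$, such that
$$(y-b_m)^i\mbox{ divides }F(a_m,b_m,y)\qquad\mbox{for all }m\in\U'.$$
If all these polynomials $F(a_m,b_m,y)$ are zero, then $\U'$ belongs to a curve of degree at most $d$. Suppose that this is not so. As $e<p$, we can replace $F$ by a derivative with respect to $y$ so that the divisibility still holds, and the order is exactly $i$ for some $m_0\in\U'$.

The points $(a_m,b_m)$, $m\in\U'$, are common zeros of two coprime polynomials in $\K[a,y]$ of bidegree at most $(k+1,e)$. They therefore impose independent conditions on the polynomials of bidegree $(2k+2,2e)$. (In this bidegree, the Koszul resolution of the complete intersection in $\mathbb{P}^1\times\mathbb{P}^1$ involves only line bundles of non-negative bidegree, and these have no higher cohomology.) So some $g(a,y)$ of this bidegree vanishes at all these points except the one given by $m_0$. Apply (\ref{sum2}) to
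$$\Phi=\Psi_0(0,b;1,a)\,g(a,y)\,A(y)^{i+1}F(a,b,y).$$
Its degree is at most $k+(2k+2)+d=i$ in $a,b$, and at most $3e+o(p)$ in $y$. The term of $m$ vanishes if $m\in\Gamma_\Psi$, by the first factor. It vanishes if $m$ divides $H$, since then $A(b_m)=0$. It vanishes if $m\in\U'\setminus\{m_0\}$, since then $gF$ has order at least $i+1$ at $y=b_m$. The term of $m_0$ is non-zero, a contradiction.

{\bf Step 3:} The contradiction. By Step 2, all but $o(p)$ lines of $\A$ belong to a reduced curve $\Gamma$ of bounded degree. Suppose that a component $\Gamma_1$ of degree at least $2$ contains $\Omega(p)$ of them. Each of these meets the others in $\Omega(p)$ distinct points, and only $o(p)$ of those points lie on a line of $\A$ outside $\Gamma$. This contradicts Lemma \ref{curved}.

So all but $o(p)$ lines of $\A$ pass through one of boundedly many points $O_1,O_2,\dots,O_t$. We may assume that each $O_j$, $j\geq3$, lies on $\Omega(p)$ lines of $\A$. By Lemma \ref{centroid}(b), these points are not all on the line $O_1O_2$, so we may assume that $O_3$ is affine. Write $O_j=(x_j,y_j)$ if $O_j$ is affine.

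Let $x=s$ be a marked line containing no affine $O_j$. It has $\Omega(p)$ good vertices $(s,y)$ at which each of the other lines of $\A$ contains exactly one $O_j$, and one of them contains $O_3$. Two of these vertices give the same set $I$ of indices $j$. The line joining $(s,y)$ to $O_j$ has slope $(y-y_j)/(s-x_j)$ if $O_j$ is affine, and constant slope otherwise. At both vertices the slopes add up to zero, and subtracting gives
$$\sum_{j\in I,\ O_j\ \mathrm{affine}}\frac{1}{s-x_j}=0.$$
For each $I$ containing $3$, the left-hand side is a non-zero rational function of $s$. So the number of marked lines is bounded, a contradiction.
\end{proof}

\begin{lemma}\label{double}
The number of double points is $o(p^2)$.
\end{lemma}
\begin{proof}
Suppose that there are at least $4\kappa p^2$, where $0<\kappa<1$ is fixed. Call a line of $\A$ {\em rich} if it has at least $\kappa p$ double points. Take a squarefree web $\Psi=\Psi_0\Psi_1$ of type $(k,e)$ containing $\A$, with $k$ bounded and $e\leq\kappa p/2$.

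Let $\ell$ be rich, with coordinates as in Lemma \ref{centroid}(c). For $z=(x,0)$, put $w(z)=(w_1(x),w_0(x))$, and let $\lambda_\ell(z)$ be the line through $z$ with direction $w(z)$. At a good double point $z$, this is the second line of $\A$ through $z$. So $\lambda_\ell$ is a non-constant rational map from $\ell$ to the dual plane. Call $\ell$ {\em special} if its image lies in $\Gamma_\Psi$. The image is then dense in an irreducible component $\Gamma(\ell)$ of $\Gamma_\Psi$.

First, we show that only $o(p)$ rich lines are not special. Fix $j\geq1$. For $i\leq j$, the polynomial $(\delta^i\Psi)(z;w(z))$ has degree at most $e+(k+j)\rho$ in $x$. It vanishes at the good double points of $\ell$, and there are at least $\kappa p-\rho$ of these. So it is zero for large $p$. We have $\delta^i\Psi=\Psi_0\,\delta^i\Psi_1$. Hence, if $\ell$ is not special, then $(\delta^i\Psi_1)(z;w(z))=0$ for all $i\leq j$ and all $z\in\ell$. By Taylor's formula, $\Psi_1$ and $\delta\Psi_1$, evaluated at $(z+tw(z);w(z))$, are divisible by $t^j$. For all but finitely many $z$, the vector $w(z)$ is transversal to $\ell$, and Lemma \ref{web}(b) shows that $t^j$ divides $\Delta(z+tw(z))$. So $\ell$ is a component of $\Delta$ of multiplicity at least $j$. There are at most $(2k+1)e/j$ such lines, and $j$ is arbitrary.

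At most $2\kappa p^2$ double points lie on a line that is not rich. So there are at least $\kappa p^2$ double points $\ell\cap\ell'$ such that $\ell$ and $\ell'$ are special and the point is good for both. For these, $\ell'\in\Gamma(\ell)$ and $\ell\in\Gamma(\ell')$. Hence there are components $\Gamma_1,\Gamma_2$ of $\Gamma_\Psi$, possibly equal, and $\Omega(p^2)$ such pairs with
$$\ell\in\Gamma_1=\Gamma(\ell'),\qquad \ell'\in\Gamma_2=\Gamma(\ell).$$
In particular, $\Omega(p)$ lines $\ell$ occur in $\Omega(p)$ pairs each. There are two cases.

{\bf Case 1:} One of the two components is not a pencil. By symmetry, let it be $\Gamma_2$. The projection of $\Gamma_2$ from the point $\ell$ of the dual plane has the inverse $\lambda_\ell$, so it has degree one. This forces $\ell\in\Gamma_2$. Our double points are then full for the curve $\Gamma_2$, contradicting Lemma \ref{curved}.

{\bf Case 2:} Both are pencils, with centres $O_1$ and $O_2$. The centres are different, since the double points are. This contradicts Lemma \ref{pencils}.
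\end{proof}

\begin{theorem}\label{planar}
The set $\S$ contains all but $o(p)$ lines of a pencil or a triangle.
\end{theorem}
\begin{proof}
As noted after Lemma \ref{field}, we may assume that the lines of $\A$ are not concurrent.

First, we show that almost all of $\A$ belongs to a cubic. Homogenize $P$ and $Q$ to degree $D$, the coefficients $Q_x$, $Q_y-P_x$, $-P_y$ of $J$ to degree $D-1$, and $E$ to degree $3D-1$. The forms $P,Q$ are coprime, as the line at infinity is not invariant. The scheme $P=Q=0$ consists of the radial vertices, which are reduced points, and of a remainder $Z$ of some length $L$.

Let $A$ be a linear combination of $P$ and $Q$ having no factor in common with $E$. Since $E\in(P,Q)^2$, the points of $Z$ contribute at least $2L$ to the intersection number of $A$ and $E$. A radial vertex contributes at least the number of lines of $\A$ through it. By Lemmas \ref{centroid} and \ref{double}, these numbers add up to at least $N(D-2\rho)-o(p^2)=3D^2-o(p^2)$. The intersection number is $D(3D-1)$, so $L=o(p^2)$.

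Hence a non-zero form $F$ of degree $e=o(p)$ vanishes on the scheme $Z$. The coefficients of $J$ vanish at the radial vertices. By Max Noether's theorem,
$$FJ=PJ_1+QJ_2,$$
where $J_1,J_2$ are quadratic forms in $u,v$ with coefficients of degree at most $e$. Put $\Psi=uJ_1+vJ_2$. Then $\Psi(x,y;P,Q)=FE\neq0$, so $\Psi$ is a web of type $(3,e)$. Along a line of $\A$ with direction $(u,v)$, we have $uQ-vP=0$, and so $J=0$. Moreover, $(P,Q)$ is a non-zero multiple of $(u,v)$ at a general point of the line. So $\Psi$ contains $\A$. Applying Lemma \ref{web}(c) to its squarefree part, we see that a set $\A'$ of $3D-o(p)$ lines of $\A$ belongs to a curve of degree at most $3$.

Suppose that $\ell\in\A'$ belongs to no linear component of this curve. Then each of its vertices is on at most two other lines of $\A'$, so $|\A'|\leq2D+1$, which is false. By Lemma \ref{centroid}(a), it follows that $\A'$ is divided over three pencils, with $D-o(p)$ lines in each. Their centres are rational, and by Lemma \ref{centroid}(b) they are not collinear. So, in suitable rational coordinates, $\A$ contains the lines
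$$X_1=\alpha X_0\ (\alpha\in A_0),\qquad X_2=\alpha X_1\ (\alpha\in A_1),\qquad X_0=\alpha X_2\ (\alpha\in A_2),$$
where each $A_i\subseteq\F^*$ has $D-o(p)=(1/2+o(1))p$ elements.

For $\alpha\in A_0$, the points $(1,\alpha,t)$ with $t\in\alpha A_1\cup A_2^{-1}$ are vertices on one line, so there are at most $D$ of them. Thus $\alpha A_1$ and $A_2^{-1}$ differ in $o(p)$ elements. So $|hA_1\cap A_1|=(1-o(1))|A_1|$ for all $h$ in the quotient set $H=A_0/A_0$. As $\sum_{h\in\F^*}|hA_1\cap A_1|=|A_1|^2$, we get $|H|\leq(1+o(1))|A_1|<3|A_0|/2$.

We finish with a well-known argument of Freiman. If $h=\alpha/\alpha'$ with $\alpha,\alpha'\in A_0$, then $A_0/\alpha$ and $A_0/\alpha'$ lie in $H$, so $|hA_0\cap A_0|>|A_0|/2$. Hence $hA_0$ and $h'A_0$ meet for all $h,h'\in H$, and $H$ is a subgroup. It has order $(1/2+o(1))p$, so it is the group of non-zero squares. By symmetry, each $A_i$ lies in a coset of $H$. Since $\alpha A_1$ meets $A_2^{-1}$, there are $\alpha_i\in A_i$ with $\alpha_0\alpha_1\alpha_2=1$. So our lines belong to the triangle defined by $X_0$, $X_1/\alpha_0$ and $\alpha_2X_2$.
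\end{proof}

\section{Partial covers of $\PG(n,p)$}

We first extend Theorem \ref{planar}, keeping the conventions of Section \ref{plane}. The dimension $n\geq2$ may vary with $p$.

\begin{lemma}\label{lift}
Let $\S$ be a set of at most $(3/2+o(1))p$ hyperplanes of $\PG(n,p)$ with $o(p^n)$ holes. Then $\S$ contains all but $o(p)$ hyperplanes of a pencil or a triangle.
\end{lemma}
\begin{proof}
View the hyperplanes as linear forms on $\F^{n+1}$, up to scalars, and pull them back by a uniformly random linear map $\F^3\to\F^{n+1}$. A given form becomes zero with probability $p^{-3}$. A given point of $\PG(2,p)$ becomes a hole with probability $o(1)$. Three given independent forms become dependent with probability at most $2/p$. By Markov's inequality, there is a map for which no form of $\S$ becomes zero, the resulting set of lines has $o(p^2)$ holes, and only $O(p^2)$ independent triples in $\S$ become dependent. We apply Theorem \ref{planar} to this set of lines.

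Consider the pencil, or one of the three pencils of the triangle, given by that theorem. For each of its lines that occurs, choose one preimage in $\S$. These $\Omega(p)$ forms include only $O(p^2)$ independent triples, so some pair lies in boundedly many such triples. Hence all but boundedly many of the forms lie in a $2$-dimensional space. This settles the case of a pencil.

In the case of a triangle, we obtain $2$-dimensional spaces $V_1,V_2,V_3$, which are mapped onto its three pencils. Each contains $(1/2+o(1))p$ members of $\S$, and only $o(p)$ members lie in none of them. If $V_1+V_2+V_3$ has dimension $3$, then the pull-back is an isomorphism on this space and we are done.

Suppose that the dimension is larger. There are $(1/8+o(1))p^3$ triples of hyperplanes $L_i\in V_i$ with $L_1,L_2,L_3\notin\S$. For $\{i,j,k\}=\{1,2,3\}$, the images of $V_j$ and $V_k$ modulo $V_i$ are non-zero and span at least two dimensions. So all but $O(p^2)$ of our triples satisfy $\dim\langle V_i,L_j,L_k\rangle=4$ for each $i$. For such a triple, the probability that a random vector is annihilated by $L_1,L_2,L_3$, but by none of the spaces $V_i$, is at least $p^{-3}-3p^{-4}$. These events are disjoint. So a proportion $1/8-o(1)$ of all vectors lies on no member of $\S$ in the three pencils. The other members cover a proportion $o(1)$, which contradicts the bound on the number of holes.
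\end{proof}

\begin{theorem}\label{main}
There are absolute constants $c>0$ and $p_0$ with the following property. Let $p\geq p_0$ be prime, let $n\geq2$, and let $\S$ be a set of $p+a$ hyperplanes of $\PG(n,p)$, $a\leq(1/2+c)p$, with at most $cp^n$ holes. Then there is a pencil or a triangle $\T$ such that $j=|\T\setminus\S|$ satisfies
$$j\leq p/10\qquad\mbox{and}\qquad|\Ha|\geq j(p-a+1-j)p^{n-2}.$$
In particular, $\S$ contains all but at most $3|\Ha|/p^{n-1}$ hyperplanes of $\T$.
\end{theorem}
\begin{proof}
If no choice of $c$ and $p_0$ guaranteed a $\T$ with $j\leq p/10$, then there would be a sequence of counterexamples with $c\to0$ and $p\to\infty$. This contradicts Lemma \ref{lift}. We may assume that $c\leq1/15$.

Let $\pi\in\T\setminus\S$. By the dual of Result \ref{tangents}, at least $(2p+1-|\T|)p^{n-2}$ points of $\pi$ lie on no other member of $\T$. They lie in the affine space $\pi\setminus\pi'$, where $\pi'$ is another member of $\T$. So each of the $p+a-|\T|+j$ hyperplanes of $\S\setminus\T$ contains at most $p^{n-2}$ of them, and at least $(p-a+1-j)p^{n-2}$ of them are holes. Different choices of $\pi$ give different holes. Finally, $p-a+1-j\geq p/3$.
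\end{proof}

\begin{corollary}\label{gap}
For every prime $p\geq p_0$, a minimal blocking set of $\PG(n,p)$ with at most $(3/2+c)p$ points is a line or a projective triangle.
\end{corollary}
\begin{proof}
The dual cover $\S$ has no holes, so it contains a pencil or a triangle $\T$ by Theorem \ref{main}. Minimality gives $\S=\T$.
\end{proof}

The classical construction of Megyesi shows that the length of this gap has the right order of magnitude.

\begin{example}\label{megyesi}
Let $p\equiv1\pmod3$, and let $H$ be the group of non-zero cubes. Take the three lines $X_i=0$, the lines $X_1=\alpha X_0$ with $\alpha\in H$, and the lines $X_2=\beta X_0$ and $X_2=\beta X_1$ with $\beta\in\F^*\setminus H$. They form a minimal cover of $\PG(2,p)$ of size $(5p+4)/3$.
\end{example}

\begin{remark}
By Example \ref{megyesi}, Corollary \ref{gap} fails for $c>1/6$. Result \ref{gacs} suggests that it holds for every $c<1/6$. Our proof needs $\rho/p$ to be small, and leaves this question open.
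\end{remark}

\begin{thebibliography}{99}
\bibitem{AGL} J.C. Art\'es, B. Gr\"unbaum, and J. Llibre, On the number of invariant straight lines for polynomial differential systems. {\em Pacific J. Math.} {\bf 184} (1998), 207--230.
\bibitem{B} A. Blokhuis, On the size of a blocking set in $\PG(2,p)$. {\em Combinatorica} {\bf 14} (1994), 111--114.
\bibitem{BBW} A. Blokhuis, A.E. Brouwer, and H.A. Wilbrink, Blocking sets in $\PG(2,p)$ for small $p$, and partial spreads in $\PG(3,7)$. {\em Adv. Geom.} (2003), special issue, S245--S253.
\bibitem{DSV} S. Dodunekov, L. Storme, and G. Van de Voorde, Partial covers of $\PG(n,q)$. arXiv:1210.1002.
\bibitem{ESZ} J.S. Ellenberg, J. Solymosi, and J. Zahl, New bounds on curve tangencies and orthogonalities. {\em Discrete Anal.} (2016).
\bibitem{FP} M. Falla Luza and J.V. Pereira, Extactic divisors for webs and lines on projective surfaces. {\em Michigan Math. J.} {\bf 67} (2018), 743--756.
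\bibitem{G} A. G\'acs, On a generalization of R\'edei's theorem. {\em Combinatorica} {\bf 23} (2003), 585--598.
\bibitem{LS} L. Lov\'asz and A. Schrijver, Remarks on a theorem of R\'edei. {\em Studia Sci. Math. Hungar.} {\bf 16} (1981), 449--454.
\bibitem{MP} D. Mar\'in and J.V. Pereira, Rigid flat webs on the projective plane. {\em Asian J. Math.} {\bf 17} (2013), 163--191.
\bibitem{Su} M. Sudan, Decoding of Reed Solomon codes beyond the error-correction bound. {\em J. Complexity} {\bf 13} (1997), 180--193.
\bibitem{Sz1} P. Sziklai, On small blocking sets and their linearity. {\em J. Combin. Theory, Ser. A} {\bf 115} (2008), 1167--1182.
\bibitem{Sz2} P. Sziklai, The linearity conjecture. arXiv:2610.30503.
\bibitem{SzW} T. Sz\H{o}nyi and Zs. Weiner, A stability theorem for lines in Galois planes of prime order. {\em Des. Codes Cryptogr.} {\bf 62} (2012), 103--108.
\end{thebibliography}
\end{document}
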